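\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\Qp}{\mathbb Q_p}
\newcommand{\Qb}{\overline{\mathbb Q}_p}
\newcommand{\sG}{\mathscr G}
\newcommand{\sK}{\mathscr K}
\newcommand{\Op}{\mathscr L}
\newcommand{\cB}{\mathcal B}
\newcommand{\cO}{\mathcal O}
\newcommand{\M}{\mathrm M}
\newcommand{\HH}{\mathbb H}
\newcommand{\PP}{\mathbb P}
\newcommand{\WW}{\mathbb W}
\newcommand{\LL}{\mathrm{LL}}
\newcommand{\hL}{\widehat{\mathrm{LL}}}
\newcommand{\JL}{\mathrm{JL}}
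\newcommand{\St}{\mathrm{St}}
\newcommand{\bN}{\mathbf N}
\newcommand{\mm}{\mathbf m}
\newcommand{\nn}{\mathbf n}
\newcommand{\fm}{\mathfrak m}
\newcommand{\bPi}{\mathbf\Pi}
\newcommand{\et}{\text{\rm\'et}}
\newcommand{\pet}{\text{\rm p\'et}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\Bcr}{\mathrm B^+_{\mathrm{cr}}}
\newcommand{\hot}{\mathbin{\widehat\otimes}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\tr}{tr}

\title[Factorization for every prime]{Factorization of the cohomology of $p$-adic local systems on the Drinfeld half-plane for every prime}
\author{Claude}
\date{Autonomous unpublished manuscript}

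\begin{document}

\begin{abstract}
For $p>3$, Colmez--Dospinescu--Nizio\l{} and Vanhaecke factorized the first \'etale cohomology group over $\Qb$ of the Drinfeld tower, using the $p$-adic Langlands correspondence over Kisin rings. We prove this factorization for every prime and in all weights. We also determine the larger cohomology over $\mathbb C_p$. Its multiplicity spaces consist of the bounded operators, from a universal unitary completion to a space of periods, that satisfy an explicit system of equations. The cohomology over $\Qb$ consists of the compact solutions. We give a local proof of the underlying finite length theorem modulo $p$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Let $p$ be any prime. Write $\sG=\Gal(\Qb/\Qp)$ and $G=\GL_2(\Qp)$, and let $\check G$ be the multiplicative group of the quaternion division algebra over $\Qp$. Let $C$ be the completion of $\Qb$, and let $L$ be a large enough finite extension of $\Qp$. We write $\M^n$ for the $n$-th Drinfeld covering of the half-plane $\HH$, divided by the central subgroup $p^{\Z}$ of $G$. It is a rigid curve over $\Qp$.

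Colmez, Dospinescu and Nizio\l{} \cite{CDN2} described $H^1_{\et}(\M^n_{\Qb},L(1))$ through the $p$-adic Langlands correspondence in families over Kisin rings. Vanhaecke \cite{V2}, building on \cite{V1}, extended this to the symmetric algebra $\Sym\mathbb V(1)$ of the universal local system, where all regular weights and the semistable representations occur. These works leave two points open.
\begin{itemize}
\item Both assume $p>3$, and both suggest that this may be unnecessary. For $p=3$ and constant coefficients, \cite{CDN2} reaches the blocks containing no twist of the Steinberg representation. The hypothesis enters the global proof of a finiteness theorem modulo $p$, and the computations with the endomorphism rings of blocks.
\item Both describe only the cohomology over $\Qb$, which is a subspace of the cohomology over $C$. The authors of \cite{CDN2} report that they found no interpretation of the quotient.
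\end{itemize}
We remove the hypothesis on $p$, and we describe the cohomology over $C$.

\subsection{Statement of the results}

\begin{theorem}\label{main}
For every prime $p$ and every $n\geq0$ there is an isomorphism of topological $L[G\times\sG\times\check G]$-modules
\[
H^1_{\et}(\M^n_{\Qb},\Sym\mathbb V(1))\cong
\bigoplus_\lambda\bigoplus_M\Bigl(\widehat{\bigoplus_{\cB}}\
(\bPi^\lambda_{\cB,M})'\otimes\rho^\lambda_{\cB,M}\otimes\check R^\lambda_{\cB,M}\Bigr)\otimes_L\JL^\lambda_M .
\]
\end{theorem}

The terms are those of \cite[Th\'eor\`eme 1.1]{V2}.
\begin{itemize}
\item The index $\lambda=(\lambda_1,\lambda_2)$ runs over the Hodge--Tate weights $0\le\lambda_1<\lambda_2$, and $M$ over the special or cuspidal types of level at most $n$. The index $\cB$ runs over the blocks of representations of $G$ modulo $p$. The factor $\JL^\lambda_M$ is the locally algebraic representation of $\check G$ attached to $(\lambda,M)$.
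\item The tensor products are taken over the Kisin ring $R^\lambda_{\cB,M}$ and are completed $p$-adically. The module $\check R^\lambda_{\cB,M}$ is the continuous $L$-dual of this ring.
\item The family $\rho^\lambda_{\cB,M}$ interpolates the Galois representations $V$ parametrized by the Kisin ring. The family $(\bPi^\lambda_{\cB,M})'$, written $\bPi(\rho^\lambda_{\cB,M})'$ in \cite{V2}, interpolates the duals of the associated Banach representations $\bPi(V)$. Interpolation determines both families when the Kisin ring is a product of principal ideal domains; see Theorem \ref{kisin} and Remark \ref{unique}.
\end{itemize}

For the next statement fix $(\lambda,M)$ and put $w=\lambda_2-\lambda_1$. Let $H\subset H_C$ be the multiplicity spaces of $\JL^\lambda_M$ in the cohomology over $\Qb$ and over $C$. If $M$ is special and $w=1$, both are a twist of the dual of the continuous Steinberg representation, for every $p$ \cite[\S1]{CDN1}. By convention this is the corresponding term of Theorem \ref{main}. \emph{We exclude this case from now on.}

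In \S\ref{types} we define, from Fontaine's rings, two Banach representations $X,Y$ of $\sG$ and a two-dimensional space $\Theta$ of equivariant maps $X\to Y$. Let $\PP$ be the projective line of lines in $\Theta$. A closed point $x\in\PP$, with residue field $L_x$, gives a map $\theta_x\colon X\otimes L_x\to Y\otimes L_x$. The kernels $V_x=\ker\theta_x$ are exactly the representations parametrized by the Kisin rings. Put $\Pi_x=\bPi(V_x)$, and let $U_{\cB}$ be the set of $x$ for which $\Pi_x$ lies in the block $\cB$.

Let $\LL$ be the locally algebraic representation of $G$ attached to $(\lambda,M)$, and $\hL$ its universal unitary completion. There is a nonzero equivariant map $j_x\colon\hL\to\Pi_x$, unique up to $L_x^\times$. Set
\[
\sK=\bigcap_x\ker\Bigl(\Theta\otimes_L\hL\longrightarrow
\bigl((\Theta\otimes L_x)/L_x\theta_x\bigr)\otimes_{L_x}\Pi_x\Bigr).
\]
Let $\Op$ be the Banach space of bounded operators $\hL\to X$. For $f\in\Op$ and $\kappa=\sum\theta_i\otimes v_i$ put $\langle\kappa,f\rangle=\sum\theta_i(f(v_i))\in Y$. Finally let $H_x\subset\Op$ be the image of $\Pi_x'\otimes_{L_x}V_x$, where $\mu\otimes z$ acts by $v\mapsto\tr_{L_x/L}(\mu(j_xv)z)$.

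\begin{theorem}\label{operators}
For every prime $p$ there is a natural $G\times\sG$-equivariant closed embedding of Banach spaces $\iota\colon H_C\to\Op$ with the following properties.
\begin{enumerate}
\item $\iota(H_C)=\{f\in\Op:\langle\kappa,f\rangle=0\text{ for all }\kappa\in\sK\}$.
\item $\iota(H)$ is the set of compact operators in $\iota(H_C)$. It is also the closure of $\sum_xH_x$.
\item The summand indexed by $\cB$ in Theorem \ref{main} is the closure of $\sum_{x\in U_{\cB}}H_x$, and the sum over $\cB$ is completed for the operator norm.
\end{enumerate}
\end{theorem}

Infinitely many blocks occur, so the completed sum depends on the norms chosen on its summands. Assertion (3) specifies them without reference to the tower. Our results are rational: they determine the integral cohomology lattice only up to commensurability.

The proofs extend two other results to all primes.

\begin{theorem}\label{finite}
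For every $p$ and $n$, and every finite extension $K/\Qp$, the group $H^1_{\et}(\M^n_K,\F_p)$ is the Pontryagin dual of a smooth representation of $G$ of finite length.
\end{theorem}

\begin{theorem}\label{kisin}
For every $p$, the ring $R^\lambda_{\cB,M}$ is the ring of bounded analytic functions on an open subspace of $\PP^{\mathrm{an}}$ whose set of classical points is $U_{\cB}$. It is a finite product of principal ideal domains if $\PP(L)\not\subset U_{\cB}$. For given $(\lambda,M)$, this condition fails for at most one block, and for none after a finite extension of $L$.
\end{theorem}

Theorem \ref{finite} is proved in \cite{CDN2}, under the restrictions above, by a globalization argument. We use instead the quotient of the tower by a unipotent subgroup. Quotients of this kind were studied in \cite{Lu,JL}, and the cancellation of partial Frobenius maps in our argument is the one familiar from Drinfeld's lemma. Theorem \ref{kisin} is due to \cite{CDN3} for cuspidal types and to \cite{V2} for special types with $p>3$; see also the earlier work of Rozensztajn \cite{Ro}. The plan of decomposing into blocks and interpolating multiplicities comes from \cite{CDN2}. Bounded differential forms, which appear in our proof for cuspidal types, were related to the $\Pi_x$ by Pan \cite{Pan} and Pei \cite{Pei}.

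\subsection{Notation}
The field $L$ contains the quadratic extensions of $\Qp$ and the fields of definition of the types. Its ring of integers is $O$, with uniformizer $\varpi$ and residue field $k$. Put $G_0=\GL_2(\Z_p)$ and $\tau=\mathrm{diag}(p,p^{-1})$. Let $Z$ be the centre of $G$, $B$ the upper triangular subgroup and $\mathsf U$ its unipotent radical. We write $(-)^\vee$ for the Pontryagin dual and $(-)'$ for the continuous linear dual.

\subsubsection{Special and cuspidal types}\label{types}
A type $M$ is a $(\varphi,N,\sG)$-module of rank two. It is \emph{cuspidal} if its Weil--Deligne representation is absolutely irreducible, and \emph{special} if $N\ne0$. The central character $\zeta$ of $\LL$ is unitary and trivial on $p$. The representation $\LL$ is the tensor product of a supercuspidal representation, or of the smooth Steinberg representation $\St$, with a twist $W$ of $\Sym^{w-1}L^2$.

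Twisting by a character reduces us to the case where $\lambda=(0,w)$ and special types are semistable. In general $X$ and $Y$ are to be twisted back. Let $D$ be the common $D_{\mathrm{pst}}$ of the representations of type $(M,\lambda)$, and put $\mathrm B_w=(\mathrm B_{\dR}^+/t^w)\otimes_{\Qp}L$.
\begin{itemize}
\item If $M$ is cuspidal, put $X=(\Bcr\otimes_{\Qp^{\mathrm{nr}}}D)^{\varphi=1}$, $Y=\mathrm B_w$ and $\Theta=D_{\dR}^*$. The space $\Theta$ acts through the natural map $X\to\mathrm B_w\otimes_LD_{\dR}$.
\item If $M$ is special, put $\alpha=p^{(w-1)/2}$. Then $D$ has a basis $e_1$, $e_0=Ne_1$, with Frobenius eigenvalues $\alpha^{-1}$, $(p\alpha)^{-1}$. Put
\[
X=(\Bcr\otimes_{\Qp}L)^{\varphi=\alpha},\qquad
Y=\mathrm B_w/(\Bcr\otimes_{\Qp}L)^{\varphi=p\alpha}.
\]
Both eigenspaces are closed subspaces of $\mathrm B_w$, since $w>1$. Let $\Theta$ be spanned by the multiplications by $1$ and by $u=\log([p^\flat]/p)$. The second is equivariant because $\sigma(u)-u\in\Qp t$ for $\sigma\in\sG$.
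\end{itemize}
In the special case, $(\mathrm B^+_{\mathrm{st}}\otimes D)^{N=0,\varphi=1}$ consists of the elements $z(e_1+ue_0)+ye_0$ with $z,y$ in the two eigenspaces. The Hodge line $L(e_1-\mathcal Le_0)$ imposes the equation $(u+\mathcal L)z+y=0$ in $\mathrm B_w$. The remaining point $\theta=1$ corresponds in the same way to $N=0$ and the line $L(e_1-e_0)$. We call this crystalline point \emph{exceptional}.

By \cite{CF}, every $\theta_x$ is surjective. The $V_x$, for $x\in\PP(\Qb)$, are absolutely irreducible and pairwise non-isomorphic. They are the representations of type $(M,\lambda)$, together with the exceptional one when $M$ is special.

We use the compatibility of the $p$-adic and classical correspondences \cite{Co,Em}, stated for all $p$ in \cite{CDP}. It shows that an absolutely irreducible non-ordinary admissible unitary Banach representation receives a nonzero map from $\LL$ if and only if it is some $\Pi_x$. The locally algebraic vectors of $\Pi_x$ are $\LL\otimes L_x$, except at the exceptional point. There they are $\pi\otimes W$, for a non-split extension $0\to\St\to\pi\to\mathbf 1\to0$.

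\subsubsection{Blocks and deformation rings}\label{blocks}
Let $\cB$ be a block of the category of smooth $O[G]$-modules of finite length with central character $\zeta$. Let $J_{\cB}$ be the sum of the injective envelopes of its irreducible objects, in the category of locally finite modules with this central character. Put $P_{\cB}=J_{\cB}^\vee$ and $E_{\cB}=\End_G(P_{\cB})$, and let $Z_{\cB}$ be the centre of $E_{\cB}$. Pa\v sk\=unas and Tung \cite[Theorems 1.1--1.4 and \S6]{PT} prove the following for every $p$.
\begin{itemize}
\item[(B1)] The ring $Z_{\cB}$ is complete, local and noetherian, and $E_{\cB}$ is finite over it. The ring $Z_{\cB}[1/p]$ is the generic fibre of the pseudodeformation ring of the block with fixed determinant. It acts on $\bPi(V)$ through the trace of $V$.
\item[(B2)] The formula $\Pi(\mm)'=\mm\otimes_{E_{\cB}}P_{\cB}$ defines an anti-equivalence from finite-dimensional right $E_{\cB}[1/p]$-modules to admissible unitary Banach representations of finite length in $\cB$.
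\item[(B3)] Let $\fm\subset Z_{\cB}[1/p]$ correspond to an absolutely irreducible $V$ over $L$. Then $\bPi(V)$ is the only irreducible object killed by $\fm$. Colmez's functor makes the objects of finite length killed by a power of $\fm$ anti-equivalent to the modules of finite length over the fixed-determinant deformation ring of $V$.
\end{itemize}
By Morita theory, the completion $\widehat Z_{\fm}$ in (B3) is this deformation ring, and the completion of $E_{\cB}[1/p]$ is a matrix algebra $M_d(\widehat Z_{\fm})$.

These statements concern absolute blocks. Any block may be viewed as absolute over an unramified extension of $L$ \cite[Remarque 1.9]{CDN3}. Our constructions commute with finite extensions of $L$, up to splitting of blocks and Morita equivalence. So in an argument at a closed point we assume that the point is $L$-rational and that the irreducible objects above it are absolutely irreducible.

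Let $\fm_x\subset Z_{\cB}[1/p]$ be the maximal ideal attached to $x\in U_{\cB}$. The \emph{Kisin ring} is the reduced ring
\[
R=R^\lambda_{\cB,M}=Z_{\cB}[1/p]\Big/\bigcap_{x\in U_{\cB}}\fm_x .
\]

\subsubsection{Cohomology of the local system}\label{cohom}
The tower is a $G$-equivariant torsor over $\HH$ under the profinite group $\check G/p^{\Z}$. A stable lattice in the dual of $\JL^\lambda_M$ defines an equivariant $O$-local system $\WW$ on $\HH$, and
\[
H_C=\Bigl(\varprojlim_jH^1_{\et}(\HH_C,\WW(1)/\varpi^j)\Bigr)[1/p],\qquad
H=\Bigl(\varprojlim_j\varinjlim_{[K:\Qp]<\infty}H^1_{\et}(\HH_K,\WW(1)/\varpi^j)\Bigr)[1/p].
\]
For a finite local system $\mathcal F$, the group $H^1_{\et}$ is the inverse limit of the corresponding groups on an exhaustion by $G_0$-stable affinoids. These are discrete smooth $G_0$-modules. The limit therefore has a topology and an action of $O[[G_0]]$.

Let $\Lambda_C\subset H_C$ be the image of the integral cohomology. As $\WW$ has no nonzero geometric sections, the torsion of the integral cohomology is finite. If $\varpi^c$ kills it, multiplication by $\varpi^c$ gives embeddings
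\begin{equation}\label{embed}
\Lambda_C/\varpi^j\hookrightarrow H^1_{\et}(\HH_C,\WW(1)/\varpi^{j+c}).
\end{equation}
The kernel and cokernel of $H^1_{\et}(\HH_K,\mathcal F)\to H^1_{\et}(\HH_C,\mathcal F)^{\sG_K}$ embed in $H^1$ and $H^2$ of $\sG_K$ with coefficients in $H^0(\HH_C,\mathcal F)$. These groups are finite and die over a larger $K$. Hence $H=\Lambda[1/p]$, where $\Lambda\subset\Lambda_C$ consists of the vectors whose class modulo each $\varpi^j$ has open stabilizer in $\sG$. Equivalently, $H$ is the set of vectors of $H_C$ whose orbit map under $\sG$ is continuous for the norm.

\subsection{Plan of the article}
Section 2 shows that the Kisin ring is regular and acts on the part of $\hL$ belonging to a block. In \S\ref{equations} we embed $H_C$ in $\Op$ and show that it is cut out by some subspace of $\Theta\otimes\hL$. Theorem \ref{finite} is proved in \S\ref{finiteness}, and it gives the block decomposition in \S\ref{decomposition}. In \S\ref{end} we identify the equations and deduce the other theorems.

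\section{Kisin rings}

\subsection{Finitely generated representations}
Versions of the next lemma appear in \cite[\S1]{CDN2} and \cite[Proposition 5.16]{Pa}. We include a proof that works for every $p$.

\begin{lemma}\label{fg}
\begin{enumerate}
\item Let $\pi$ be a finitely generated smooth $k[G]$-module of infinite length, with a central character trivial on $p$. For all but finitely many $a\in\bar k^\times$, the module $\pi\otimes k(a)$ has an irreducible quotient $\Ind_B^G\chi$ with $\chi(\tau)=a^{-2}$.
\item The module $J_{\cB}$ is injective among all smooth $O$-torsion representations with central character $\zeta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $I=\ind_{G_0Z}^G\sigma$ with $\sigma$ irreducible. By \cite{BL,Br1}, we have $\End_G(I)=k[T]$, the module $I$ has infinite length, and its proper quotients have finite length. Thus no nonzero subrepresentation of $I$ has finite length, and nonzero endomorphisms of $I$ are injective. For $a\ne0,\pm1$ the quotient $I/(T-a)$ is a principal series as in (1). It follows that a finitely generated smooth torsion representation with central character has a finite filtration whose graded pieces are of the form $I$ or of finite length.

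For (1), the last piece of the form $I$ gives a quotient $\pi_1$ of $\pi$ and an extension $0\to I\to\pi_1\to\pi_2\to0$ with $\pi_2$ of finite length. For almost all $a$, the block of $I/(T-a)$ contains no constituent of $\pi_2$. Then $I\to I/(T-a)$ extends to $\pi_1$.

For (2), it suffices to show that an essential extension of $J_{\cB}$ is locally finite. Otherwise it contains a finitely generated module of infinite length. The first piece of the form $I$ then gives a submodule $\pi_1$ with $0\to\pi_0\to\pi_1\to I\to0$ and $\pi_0$ of finite length. As $\pi_0$ is admissible, $\Ext^1_G(I,\pi_0)=\Ext^1_{G_0Z}(\sigma,\pi_0)$ is finite. So a nonzero element of $k[T]$ kills the class of $\pi_1$, and $I$ embeds in $\pi_1$. This copy of $I$ meets $J_{\cB}$ trivially, a contradiction.
\end{proof}

Let $\Xi$ be a unitary Banach representation with central character $\zeta$ and unit ball $\Xi^+$, such that $\Xi^+/\varpi$ is finitely generated. Quotients of finite sums of copies of $\hL$ are examples. Put
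\[
\bN^+(\Xi)=\Hom_G^{\mathrm{cont}}(\Xi^+,J_{\cB})^\vee,\qquad\bN(\Xi)=\bN^+(\Xi)[1/p].
\]
The compact left $E_{\cB}$-module $\bN^+(\Xi)$ is $O$-torsion free by Lemma \ref{fg}(2). It is finitely generated by Nakayama's lemma, because $\Hom_G(\Xi^+/\varpi,\pi)$ is finite for irreducible $\pi$. By adjunction modulo each $\varpi^j$,
\begin{equation}\label{fibre}
\bN(\Xi)'=\Hom_G^{\mathrm{cont}}(P_{\cB},\Xi'),\qquad
\Hom_G(\Xi,\Pi(\mm))=(\mm\otimes_{E_{\cB}}\bN(\Xi))^*,
\end{equation}
where $\Xi'$ has the weak topology and $\mm$ is as in (B2). We write $\bN=\bN(\hL)$.

\subsection{Infinitesimal deformations}

\begin{lemma}\label{continuous}
Let $x\in U_{\cB}$ be $L$-rational. If $y\in\PP(L)$ tends to $x$, then eventually $y\in U_{\cB}$, and the characters $Z_{\cB}[1/p]\to L$ attached to $y$ converge pointwise to the one attached to $x$.
\end{lemma}

\begin{proof}
Write $X=V_x\oplus X_1$ with $X_1$ closed. Then $\theta_x\colon X_1\to Y$ is an isomorphism, and so is $\theta_y\colon X_1\to Y$ for $y$ near $x$. Hence $V_y$ is the graph of a map $V_x\to X_1$ that tends to zero. Since $\sG$ acts on $X$ by uniformly bounded operators, $\tr V_y$ tends to $\tr V_x$ uniformly. Now apply (B1).
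\end{proof}

\begin{proposition}\label{regular}
The ring $Z_{\cB}[1/p]$ acts on $\bN$ through $R$. The map $x\mapsto\fm_x$ is a bijection from $U_{\cB}$ onto the closed points of $\Spec R$, and it preserves residue fields. The ring $R$ is regular of pure dimension one, $\bN$ is a faithful projective $R$-module, and $E_{\cB}\otimes_{Z_{\cB}}R=\End_R(\bN)$.
\end{proposition}

\begin{proof}
\emph{The support.} By \eqref{fibre}, a closed point is in the support of $\bN$ if and only if $\LL$ maps nontrivially to an irreducible object above it. Such an object cannot be ordinary. Indeed, a nonzero map $\LL\to\Ind_B^G\chi$ gives a $\mathsf U$-invariant linear form on $\LL$. This form factors through the Jacquet module of the smooth factor tensored with the lowest weight line of $W$. That space is zero if $M$ is cuspidal. If $M$ is special, $\tau$ acts on it by $p^{-2}p^{1-w}$, so $\chi$ is not unitary. The other ordinary objects are characters and twists of the continuous Steinberg representation. Their $\SL_2(\Qp)$-locally algebraic vectors are characters and twists of $\St$, which do not contain $\LL$.

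So the closed points of the support are the $\fm_x$. The correspondence is bijective and Galois equivariant on $\Qb$-points, hence preserves residue fields.

\emph{Reduction to tangent spaces.} Fix $x$ and put $\fm=\fm_x$. As $\Hom_G(\hL,\Pi_x)$ is a line, the completion of $\bN$ at $\fm$ is the $M_d(\widehat Z_{\fm})$-module $A^d$, for a quotient $A$ of $\widehat Z_{\fm}$. By Lemma \ref{continuous}, $\fm$ is not isolated in the support, so $\dim A\ge1$. It suffices to prove that the tangent space of $A$ has dimension at most one. For then $A\cong L[[T]]$, the image of $Z_{\cB}[1/p]$ in $\End(\bN)$ is reduced and so equals $R$, and the other assertions can be checked on completions.

A tangent vector $v\colon\widehat Z_{\fm}\to L[\epsilon]$ defines a self-extension $\Pi_v$ of $\Pi_x$. By \eqref{fibre}, $v$ factors through $A$ if and only if $j_x$ lifts to $\Pi_v$. If it does and $v\ne0$, the lift has dense image, because $\Pi_v$ is non-split. So the locally algebraic vectors of $\Pi_v$ are dense. By \cite[Th\'eor\`eme 4.1]{CDN3}, which extends \cite{Do} and holds for every $p$, the corresponding deformation of $V_x$ is then de Rham. Thus the tangent space of $A$ lies in $H^1_g(\sG,\mathrm{ad}^0V_x)$. By the Bloch--Kato formula this space has dimension
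\[
1+\dim D_{\mathrm{cr}}(\mathrm{ad}^0V_x(1))^{\varphi=1},
\]
which is $2$ at the exceptional point and $1$ elsewhere.

\emph{The exceptional point.} It remains to find one de Rham direction $v$ along which $j_x$ does not lift. Let $\Xi$ be the universal unitary completion of $\ind_{G_0Z}^GW=(\ind_{G_0Z}^G\mathbf 1)\otimes W$, with its spherical Hecke operator $T$. With $\pi$ as in \S\ref{types}, $\Hom_G(\Xi,\Pi_x)=\pi^{G_0}$ is a line. As above, it follows that near $\fm$ the operator $T$ acts on $\bN(\Xi)$ by a regular function $h$ on $\Spec Z_{\cB}[1/p]$.

Let $S$ be the generic fibre of the framed crystalline deformation ring through $V_x$, with fixed weights and determinant. It is reduced and carries a universal $\varphi$-module \cite[Theorems 2.5.5 and 3.3.8]{Ki}. Replace $\Spec S$ by an affine neighbourhood of $V_x$ on which $h$ is defined and the representations are absolutely irreducible. At a closed point $s$, the locally algebraic vectors of $\bPi(V_s)$ are the tensor product of $W$ with an unramified principal series. Its Hecke eigenvalue is $c\tr\varphi(s)$, for a constant $c\ne0$. So $s$ maps into the support of $\bN(\Xi)$, and $h(s)=c\tr\varphi(s)$. Since $S$ is reduced and Jacobson, $Z_{\cB}[1/p]\to S$ kills the annihilator of $\bN(\Xi)$, and $h$ pulls back to $c\tr\varphi$.

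Let $v$ be the crystalline deformation with unchanged filtration and Frobenius eigenvalues $\alpha^{-1}(1+\epsilon)$ and $(p\alpha)^{-1}(1-\epsilon)$. Then $v(h)\notin L$. By \eqref{fibre}, $\Hom_G(\Xi,\Pi_v)$ has dimension two and $T$ is not a scalar on it. This space is $\pi_v^{G_0}$, where $\pi_v$ is the space of smooth vectors of $\Hom_L(W,\Pi_v)$.

Now $\pi_v$ is an extension of a subrepresentation of $\pi$ by $\pi$. If $j_x$ lifted, $\pi_v$ would contain $\St^{\oplus2}$. The quotient would have trivial central character and at most two constituents, all trivial. As $G/Z$ has finite abelianization, $G$ would act trivially on it. Since $\St^{G_0}=0$, the space $\pi_v^{G_0}$ would embed in this quotient, and $T$ would be a scalar. So $j_x$ does not lift.
\end{proof}

\section{Factorization of the \'etale cohomology of the local system}

\subsection{Results of \texorpdfstring{\cite{V1}}{Vanhaecke} and complements}\label{equations}
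Let $H_{\pet}$ be the multiplicity space of $\JL_M^\lambda$ in the pro-\'etale cohomology over $C$. It is a Fr\'echet space with a continuous action of $G$. A vector is \emph{bounded} if its $G$-orbit is bounded, and $(-)^{\mathrm b}$ denotes the subspace of such vectors.

The following results carry no restriction on $p$. They are \cite[Th\'eor\`eme 10.1]{V1}, the fundamental diagram of that paper with \cite[Corollaires 11.11 and 12.15]{V1}, and \cite[Th\'eor\`eme 1.3]{V1}. See also \cite[\S3.1]{V2}, and \cite{CDN1,CDN2} for $w=1$.

\begin{theorem}\label{input}
\begin{enumerate}
\item The natural continuous map $H_C\to H_{\pet}$ is a bijection onto $H_{\pet}^{\mathrm b}$.
\item Let $M$ be cuspidal. Let $\cO$ and $\Omega$ be the $M$-multiplicity spaces in the sections over $\M^n$ of the equivariant line bundles of weights $1-w$ and $1+w$, with coefficients in $L$. There is an exact sequence $0\to\cO\to\Omega\to D_{\dR}\otimes\LL'\to0$ of nuclear Fr\'echet spaces, and an equivariant commutative diagram with exact rows
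\[
\begin{array}{ccccccccc}
0&\to&Y\hot\cO&\to&H_{\pet}&\to&X\hot\LL'&\to&0\\
&&\|&&\downarrow&&\downarrow\\
0&\to&Y\hot\cO&\to&Y\hot\Omega&\to&Y\hot(D_{\dR}\otimes\LL')&\to&0.
\end{array}
\]
The right vertical map is induced by $X\to Y\otimes D_{\dR}$.
\item Let $M$ be special, and let $\LL^{\mathrm{an}}\supset\LL$ be the locally analytic Steinberg representation of the same weight. Let $Q\subset\mathrm B_w\hot(\LL^{\mathrm{an}})'$ be the closed subspace of maps that send $\LL$ into $X$. There is an equivariant exact sequence of Fr\'echet spaces
\[
0\to Y\otimes W^*\to H_{\pet}\to Q\to0.
\]
\item If $x\in\PP(L)$ is not exceptional, then $\Hom_G(\Pi_x',H_C)\cong V_x$.
\end{enumerate}
\end{theorem}

In (3), the references write our two Frobenius eigenspaces as $L\otimes_{\Q_{p^2}}(\Bcr)^{\varphi^2=p^{w\mp1}}$. The next lemma spares us from computing the class of the extension in (3).

\begin{lemma}\label{pencil}
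If $M$ is special, every continuous $L[\sG]$-linear map $X\to Y$ belongs to $\Theta$.
\end{lemma}

\begin{proof}
Fontaine \cite{Fo} proves that taking cohomology is an equivalence from the bounded derived category of $\sG$-equivariant coherent sheaves on the Fargues--Fontaine curve to that of almost $C$-representations. The latter form a full subcategory of the Banach representations of $\sG$.

Let $\mathcal E$ be the equivariant bundle attached to the $\varphi$-module $Le_1$, and let $\mathcal F=\mathcal E(1)(-w\infty)$. Their slopes are $(w-1)/2>0$ and $(1-w)/2<0$, and $X=H^0(\mathcal E)$, $Y=H^1(\mathcal F)$. So equivariant maps $X\to Y$ are classes of equivariant extensions of $\mathcal E$ by $\mathcal F$. There is no nonzero map $\mathcal E\to\mathcal F$, so these classes inject into $\Ext^1(\mathcal E,\mathcal F)^{\sG}$. The $L$-linear part of this group is
\[
L\otimes_{\Qp}H^1(\cO(1)(-w\infty))^{\sG}
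=L\otimes_{\Qp}\bigl((t\mathrm B_{\dR}^+/t^w\mathrm B_{\dR}^+)/\Qp t\bigr)^{\sG}.
\]
The $C(i)$ with $i\ne0$ have no Galois cohomology. So the last space is $H^1(\sG,L(1))$, which has dimension two.
\end{proof}

\begin{proposition}\label{cutout}
There is an equivariant closed embedding $\iota\colon H_C\to\Op$. If $\sK_0\subset\Theta\otimes\hL$ is the annihilator of its image, then the image is the annihilator of $\sK_0$.
\end{proposition}

\begin{proof}
In both cases Theorem \ref{input} gives a continuous map $H_{\pet}\to\Hom_L(\LL,X)$, for the topology of pointwise convergence. The bounded vectors of the target are the maps that are bounded on a finitely generated $O[G]$-lattice, that is, the elements of $\Op$. This defines $\iota$. It is continuous, because the image of $\Lambda_C$ is $G$-stable and pointwise bounded. We show that $\iota$ is injective and that its image is the annihilator of some subset of $\Theta\otimes\hL$. The image is then closed, and the open mapping theorem finishes the proof.

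\smallskip
\emph{The cuspidal case.} First, $\cO^{\mathrm b}=0$. Bounded functions on $\M^n_C$ are locally constant \cite[Remarque A.2]{CDN1}, which settles $w=1$. If $w>1$, let $\eta$ be the pullback of a nonzero differential on a Mumford curve of genus at least two uniformized by $\HH$. It is a bounded vector, and it has a zero on each geometric component. For a bounded section $s$ of weight $1-w$, the function $s^2\eta^{w-1}$ is bounded, hence zero. So $s=0$, and $\iota$ is injective.

Choose an affinoid whose $G$-translates form an admissible cover of $\M^n$, and let $|\cdot|$ be the corresponding seminorm on $\Omega$. Give $\Omega^{\mathrm b}$ the norm $\|\omega\|=\sup_g|g\omega|$. Its unit ball is closed and bounded in $\Omega$, hence compact in $\Omega$. We claim that
\[
\Omega^{\mathrm b}\longrightarrow D_{\dR}\otimes\hL'=(\Theta\otimes\hL)'
\]
is bounded below. Otherwise there are $\omega_i$ with $|\varpi|<\|\omega_i\|\le1$ whose classes tend to zero in norm. After translating, we may assume $|\omega_i|>|\varpi|$. A limit point of the $\omega_i$ in $\Omega$ is then a nonzero bounded form with zero class. This contradicts $\cO^{\mathrm b}=0$.

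The image of $\Omega^{\mathrm b}$ therefore meets the unit ball of $(\Theta\otimes\hL)'$ in a saturated, weakly compact submodule. By Schikhof duality, this image is the annihilator of a subspace $\sK_1\subset\Theta\otimes\hL$.

By the diagram, $f\in\Op$ lies in $\iota(H_C)$ if and only if its image in $Y\hot(D_{\dR}\otimes\LL')$ lifts to a bounded vector of $Y\hot\Omega$. In an orthonormal basis of $Y$, that image is a bounded, weakly null family $(\eta_i)$ in $(\Theta\otimes\hL)'$. If a bounded lift exists, each $\eta_i$ kills $\sK_1$. Conversely, if each $\eta_i$ kills $\sK_1$, the $\eta_i$ lift to a bounded family $(\omega_i)$ in $\Omega^{\mathrm b}$. By compactness and injectivity, $\omega_i\to0$ in $\Omega$. So $(\omega_i)$ is a bounded vector of $Y\hot\Omega$. Thus $\iota(H_C)$ is the annihilator of $\sK_1$.

\smallskip
\emph{The special case.} Put $A=Y\otimes W^*$. As $w>1$, neither $W^*$ nor $A$ has a nonzero bounded vector. The universal unitary completion of $\LL^{\mathrm{an}}$ is also $\hL$ (\cite{Br2}, \cite[\S2.1.2]{V2}). Hence $Q^{\mathrm b}=\Op$, and $\iota$ is injective. We must decide when $f\in Q^{\mathrm b}$ has a bounded lift to $H_{\pet}$.

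Since $L$ is discretely valued, $A$ is spherically complete for a suitable norm. By the Hahn--Banach theorem there is a continuous linear retraction $r\colon H_{\pet}\to A$. Let $\Sigma$ be a finite generating set of $\Gamma=\GL_2(\Z[1/p])$. As $G=G_0\Gamma$, boundedness can be tested on $\Gamma$. For $s\in\Sigma$, the map $h\mapsto r(sh)-s\,r(h)$ factors through a continuous map $d_s\colon Q\to A$. For $f\in Q^{\mathrm b}$ and $\phi\colon\Gamma\to A$, define functions on $\Sigma\times\Gamma$ by
\[
(df)(s,\gamma)=d_s(\gamma f),\qquad(\partial\phi)(s,\gamma)=\phi(s\gamma)-s\phi(\gamma).
\]
The function $df$ is bounded. If $h$ lifts $f$ and $\phi_h(\gamma)=r(\gamma h)$, then $\partial\phi_h=df$, and $h$ is bounded if and only if $\phi_h$ is. The kernel of $\partial$ consists of the $\phi_a$ with $a\in A$. Therefore $f$ has a bounded lift if and only if $df\in\partial\ell^\infty(\Gamma,A)$.

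The same formula defines $\partial$ on $\ell^\infty(\Gamma,W^*)$, and there it is bounded below. Otherwise take $\phi_i$ of norm one with $\partial\phi_i\to0$. After right translation, $|\phi_i(1)|\ge1/2$. A pointwise limit point is a nonzero bounded function $\gamma\mapsto\gamma a$ with $a\in W^*$, which is impossible. Consequently $\partial$ is the transpose of a surjection $c_0(\Sigma\times\Gamma,W)\to c_0(\Gamma,W)$. Let $\mathscr Z$ be its kernel. Bounded $A$-valued functions are the same as bounded operators from these $c_0$-spaces to $Y$. So
\[
f\in\iota(H_C)\iff\langle\xi,df\rangle=0\text{ in }Y\text{ for all }\xi\in\mathscr Z.
\]

Fix $\xi\in\mathscr Z$ and put $\ell(f)=\langle\xi,df\rangle$. Changing $r$ changes $df$ by an element of $\partial\ell^\infty(\Gamma,A)$. So $\ell$ is independent of $r$, and hence is $\sG$-equivariant. On a ball of $\Op$, the map $\ell$ is a uniform limit of finite sums, so it is continuous for the topology of $Q$. Moreover the unit ball of $\hL'$ is closed and bounded, hence compact, in $(\LL^{\mathrm{an}})'$. So the topology induced on it is the weak topology.

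For $\mu\in\hL'$, Lemma \ref{pencil} shows that $z\mapsto\ell(z\otimes\mu)$ is an element of $\Theta$. This element is linear in $\mu$ and weakly continuous on the unit ball. So there is $\kappa_\xi\in\Theta\otimes\hL$ with $\ell(z\otimes\mu)=\langle\kappa_\xi,z\otimes\mu\rangle$. In an orthonormal basis $(z_i)$ of $X$, any $f\in\Op$ is $\sum z_i\otimes\mu_i$ with $(\mu_i)$ bounded and weakly null. The partial sums are bounded in $\Op$ and converge to $f$ in $Q$. Hence $\ell(f)=\langle\kappa_\xi,f\rangle$ for all $f$, and $\iota(H_C)$ is the annihilator of the $\kappa_\xi$.
\end{proof}

We now identify $H_C$ with its image in $\Op$. The orbit map of a compact operator under $\sG$ is continuous for the norm. So \emph{every compact operator in $H_C$ belongs to $H$}.

\subsection{Finiteness results}\label{finiteness}
We use two theorems of \cite{CDN2}, proved there by local methods for an arbitrary $p$-adic field.
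\begin{itemize}
\item[(F1)] For $K/\Qp$ finite, $H^1_{\et}(\M^n_K,O/p^j)$ is profinite, and its dual is a finitely presented smooth representation of $G$ \cite[Th\'eor\`eme 0.5]{CDN2}.
\item[(F2)] If $\pi$ is an admissible smooth $k[G]$-module with a central character, then the space $\Hom_G^{\mathrm{cont}}(\pi^\vee,H^1_{\et}(\M^n_C,k))$ is finite-dimensional \cite[Th\'eor\`eme 0.7]{CDN2}.
\end{itemize}
The following congruence relation replaces the global part of their argument.

\begin{lemma}\label{congruence}
Let $k'$ be a finite field of characteristic $p$. Let $c\in H^1_{\et}(\M^n_C,k')$ be fixed by $\mathsf U$, with $\tau c=bc$ for some $b\in k'\smallsetminus\{0,1\}$. Let $\sigma$ be an element of the Weil group of $\Q_{p^2}$ that fixes $\mu_{p^\infty}$ and acts on $\overline\F_p$ by $a\mapsto a^{p^{2e}}$, with $e\ge1$. Then $\sigma c=b^{\pm e}c$, where the sign depends only on conventions.
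\end{lemma}

\begin{proof}
\emph{The quotient by $\mathsf U$.} Let $\mathbb G$ be the one-dimensional formal group over $\F_{p^2}$ with $[p](x)=x^{p^2}$, and let $\widetilde{\mathbb G}_C$ be the generic fibre over $C$ of its universal cover. By the isomorphism with the Lubin--Tate tower \cite{Fa} and by \cite[\S\S6.4, 7.2]{SW}, the Drinfeld tower at infinite level is
\[
\{(x,y)\in\widetilde{\mathbb G}_C^2:\ x\wedge y\in\Qp(1)\smallsetminus\{0\}\}.
\]
Here $x,y$ are sections of $\cO(1/2)$ on the Fargues--Fontaine curve, and $x\wedge y$ is their determinant. The group $G$ acts linearly. The Weil group of $\Q_{p^2}$ acts through $C$, up to central powers of $p$, which act trivially on $\M^n$. The connected components are the fibres of the determinant. Each is stable under $\SL_2(\Qp)$ and $\sigma$.

Fix a component $\M^\circ_\infty$, above a component $\M^\circ$ of $\M^n_C$. It is a torsor over $\M^\circ$ under a compact $p$-adic Lie group. So the kernel of $H^1_{\et}(\M^\circ,k')\to H^1_{\et}(\M^\circ_\infty,k')$ is finite, and $\SL_2(\Qp)$ acts trivially on it. The class $\sigma c-b^{\pm e}c$ lies in the $b$-eigenspace of $\tau$, and $b\ne1$. So it suffices to prove the relation on $\M_\infty^\circ$.

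Order the coordinates so that $\mathsf U$ acts by $(x,y)\mapsto(x,y+ax)$. By stability, a nonzero section $x$ of $\cO(1/2)$ vanishes nowhere, and gives an exact sequence $0\to\cO\to\cO(1/2)\to\cO(1)\to0$. The induced sequence of pro-\'etale sheaves of sections is exact, with first term $\Qp$. Hence
\[
q\colon\M^\circ_\infty\longrightarrow\Delta=\widetilde{\mathbb G}_C\smallsetminus\{0\},\qquad(x,y)\longmapsto x,
\]
is a $\mathsf U$-torsor. It commutes with $\sigma$, and $\tau$ acts on $\Delta$ by $p^{\pm1}$.

\emph{Descent.} Let $\mathcal T\to\M^\circ$ be the $k'$-torsor with class $c$. The automorphisms of $\mathcal T$ that lift elements of $\mathsf U$ form a central extension of $\mathsf U$ by $k'$. It splits as an extension of abstract groups, because $\mathsf U$ is a $\Q$-vector space and $k'$ is finite. The resulting action is continuous. Indeed, over a connected affinoid, the action of some open subgroup $\mathsf U_0\cong\Z_p$ lifts continuously to $\mathcal T$ \cite[\S2]{Sc}. The two lifts differ by a homomorphism $\mathsf U_0\to k'$, so they agree on $p\mathsf U_0$.

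Thus the pullback of $\mathcal T$ to $\M_\infty^\circ$ descends along $q$ to a class $\bar c\in H^1_{\et}(\Delta,k')$. The map $q^*$ is injective on $H^1$, since $\M^\circ_\infty$ is connected and $\Hom(\mathsf U,k')=0$. Therefore $\tau\bar c=b\bar c$. In particular $\bar c$ has finite orbit under $[p]^*$.

\emph{Artin--Schreier theory.} The tilt of $\Delta$ is the perfection of the punctured open unit disc over $C^\flat$. So $H^1_{\et}(\Delta,\F_p)=\mathcal R/(F-1)\mathcal R$, where $\mathcal R$ is the ring of Laurent series over $C^\flat$ converging on $0<|x|<1$, and $F$ is the $p$-th power map. Let $\psi$ raise the coefficients to the power $p^2$. Then $\psi\circ[p]^*=F^2$, so $\psi$ is inverse to $[p]^*$ on cohomology.

For $m\ge1$, the map $\psi^m-1$ is surjective on $\mathcal R$. Indeed, every $a\in C^\flat$ equals $a_1^{p^{2m}}-a_1$ for some $a_1$ with $|a_1|\le|a|$. Suppose that the class of $g\in\mathcal R$ is fixed by $\psi^m$. Write $(\psi^m-1)g=(F-1)g_1$ and $g_1=(\psi^m-1)g_2$. Then $g-(F-1)g_2$ has coefficients in $\F_{p^{2m}}$, and on such series $\sigma$ acts as $\psi^e$. So $\sigma=([p]^*)^{-e}$ on all classes with finite orbit under $[p]^*$. Tensor with $k'$ and apply this to $\bar c$.
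\end{proof}

\begin{proof}[Proof of Theorem \ref{finite}]
By (F1), $\pi=H^1_{\et}(\M^n_K,\F_p)^\vee$ is smooth and finitely generated. The centre acts through a finite quotient of $\Z_p^\times$. The radical $\mathfrak r$ of the group algebra of this quotient is nilpotent. So if $\pi$ has infinite length, so does $\pi/\mathfrak r\pi$, which is a finite sum of representations with central character.

Lemma \ref{fg}(1) and evaluation of induced functions at $1$ then give, for infinitely many $b\in\overline\F_p\smallsetminus\{0,1\}$, a nonzero $\mathsf U$-invariant class $c\in H^1_{\et}(\M^n_K,k')$ with $\tau c=bc$. Here $k'$ is a finite field depending on $b$. The restriction map to $\M^n_C$ has finite kernel, on which $\tau$ acts trivially. So $c$ remains nonzero over $C$.

The field $K\Q_{p^2}(\mu_{p^\infty})$ has finite residue field. Hence there is an element $\sigma$ as in Lemma \ref{congruence} that fixes $K$, and it is independent of $b$. Since $\sigma c=c$, the lemma gives $b^e=1$. This cannot hold for infinitely many $b$.
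\end{proof}

\begin{corollary}\label{lattice}
For all $j$ and $K$, the module $(\Lambda/\varpi^j)^{\sG_K}$ is dual to a smooth representation of finite length with central character $\zeta$. For irreducible $\pi$, there are only finitely many maps $\pi^\vee\to\Lambda/\varpi$ that are linear for $G$ and $O[[G_0]]$.
\end{corollary}

\begin{proof}
For large $m$, the sheaf $\WW/\varpi^i$ comes from a module over the group of the covering $\M^m\to\HH$. This module embeds in a finite sum of copies of the regular representation over $O/p^i$. So over $C$, and over any finite $K'\supset\mu_{p^i}$, the group $H^1_{\et}(\HH,\WW(1)/\varpi^i)$ maps with finite kernel to a finite sum of copies of $H^1_{\et}(\M^m,O/p^i)$. The same holds on each affinoid of an exhaustion. By (F1), Theorem \ref{finite} and d\'evissage, $H^1_{\et}(\HH_{K'},\WW(1)/\varpi^i)$ is profinite with smooth dual of finite length.

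By \eqref{embed} and \S\ref{cohom}, $(\Lambda/\varpi^j)^{\sG_K}$ is a $G$-stable $O[[G_0]]$-submodule of the image of such a group. It is closed, since representations of finite length are admissible and $O[[G_0]]$ is noetherian. The central character is read off from $\iota$. The last assertion follows from \eqref{embed} and (F2) by the same d\'evissage.
\end{proof}

\subsection{Decomposition into blocks}\label{decomposition}
We first record an automatic continuity property. For $G_1\subset G_0$ open, the augmentation ideal of $O[[G_1]]$ is generated by finitely many elements $g-1$. So the abstract $G_1$-coinvariants of a finitely generated $(O/\varpi^j)[[G_0]]$-module form a finite discrete quotient. Hence \emph{every $O[G_0]$-linear map from a finitely generated $O[[G_0]]$-module to a compact one is continuous.}

Apply this modulo $\varpi^j$ to the modules of Corollary \ref{lattice}, after composing $\iota$ with linear forms on $X$. It shows that $H\to\Op$ is $O[[G_0]]$-linear. In the same way, for $\Pi$ admissible, every bounded $G$-map $\Pi'\to\Op$ is $O[[G_0]]$-linear. Below, $\Hom_G(\Pi',-)$ denotes bounded maps.

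Let $\mm_j$ be the module of continuous $G$-maps from $P_{\cB}$ to some $(\Lambda/\varpi^j)^{\sG_K}$. Put
\[
\mm_{\cB}^+=\varprojlim_j\mm_j,\qquad\nn_{\cB}^+=\Hom_O(\mm_{\cB}^+,O),\qquad\nn_{\cB}=\nn^+_{\cB}[1/p].
\]
The module $\nn_{\cB}^+$ is compact, with commuting continuous actions of $E_{\cB}$ and $\sG$. Let $\Lambda_{\cB}$ be the $p$-adic completion of $\mm^+_{\cB}\otimes_{E_{\cB}}P_{\cB}$.

\begin{proposition}\label{gabriel}
\begin{enumerate}
\item The lattice $\Lambda$ is the $p$-adic completion of $\bigoplus_{\cB}\Lambda_{\cB}$.
\item For $\mm$ as in {\rm(B2)}, $\Hom_G(\Pi(\mm)',H)=(\mm\otimes_{E_{\cB}}\nn_{\cB})^*$.
\item The ring $Z_{\cB}[1/p]$ acts on $\nn_{\cB}$ through $R$, and $\nn_{\cB}$ is finitely generated over $R$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Corollary \ref{lattice}, $\Lambda/\varpi^j$ is a union of duals of representations of finite length. The category of such unions is the product of its blocks. By Gabriel's theory, $\Hom_G(P_{\cB},-)$ is an exact equivalence from the block $\cB$ to discrete $E_{\cB}$-modules, with inverse $-\otimes_{E_{\cB}}P_{\cB}$. By exactness, $\mm_{\cB}^+$ is torsion free and $\mm_{\cB}^+/\varpi^j=\mm_j$. Passing to the limit over $j$ gives (1), and also
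\[
\Hom_G(\Pi(\mm)',H)=\Hom_{E_{\cB}}(\mm,\mm^+_{\cB}[1/p]).
\]
The last assertion of Corollary \ref{lattice} says that $\mm_1$ has finite socle. By Nakayama's lemma, $\nn_{\cB}^+$ is finitely generated over $E_{\cB}$, hence over $Z_{\cB}$. Assertion (2) follows by duality.

Finally, let $a\in Z_{\cB}$ vanish in $R$, and view $\phi\in\mm_{\cB}^+$ as a map $P_{\cB}\to\Op$. For $\ell\in X'$, the composite $\ell\circ\phi\colon P_{\cB}\to\hL'$ is an element of $\bN'$ by \eqref{fibre}. So $a$ kills it, by Proposition \ref{regular}. As the forms $\ell$ separate points, $a$ kills $\phi$.
\end{proof}

\subsection{End of the proofs}\label{end}
The subspace $\sK_0$ is closed and $G$-stable. Put $\Xi=(\Theta\otimes\hL)/\sK_0$. The module $\bN(\Xi)$ is a quotient of $\Theta\otimes\bN$. By Proposition \ref{regular} and Morita equivalence,
\[
\bN(\Xi)=\bN\otimes_R\mathcal I\qquad\text{for a quotient $\mathcal I$ of $\Theta\otimes R$.}
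\]

\begin{proposition}\label{multiplicity}
The $R$-module $\mathcal I$ is invertible, and the morphism $\beta\colon\Spec R\to\PP$ that it defines sends $\fm_x$ to $x$. For every $L$-rational $x\in U_{\cB}$, the bounded $G$-maps $\Pi_x'\to H$ are exactly the maps $\mu\mapsto z\otimes(\mu\circ j_x)$ with $z\in V_x$.
\end{proposition}

\begin{proof}
Let $x\in U_{\cB}$, which we may assume $L$-rational. Let $\Theta_x\subset\Theta$ be the smallest subspace with $(1\otimes j_x)(\sK_0)\subset\Theta_x\otimes\Pi_x$. By \eqref{fibre}, the fibre of $\mathcal I$ at $\fm_x$ is $\Theta/\Theta_x$.

Compose a bounded $G$-map $\Pi_x'\to\Op$ with a linear form on $X$. By automatic continuity the result is the transpose of a multiple of $j_x$. So the map has the form $\mu\mapsto z\otimes(\mu\circ j_x)$ with $z\in X$. By Proposition \ref{cutout}, it takes values in $H_C$ if and only if $\Theta_x$ kills $z$. Its values have finite rank, so they then lie in $H$. Thus
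\begin{equation}\label{hom}
\Hom_G(\Pi_x',H)=\Hom_G(\Pi'_x,H_C)=\bigcap_{\theta\in\Theta_x}\ker\theta .
\end{equation}
This space is finite-dimensional by Proposition \ref{gabriel}, so $\Theta_x\neq0$.

If $x$ is not exceptional, \eqref{hom} contains a copy of $V_x$, by Theorem \ref{input}(4). The $V_y$ are irreducible and pairwise non-isomorphic, so every nonzero element of $\Theta_x$ is proportional to $\theta_x$. Hence $\Theta_x=L\theta_x$.

The exceptional point is not isolated in $\Spec R$, so it also lies in the support of $\mathcal I$. All fibres of $\mathcal I$ therefore have dimension one. As $R$ is reduced, $\mathcal I$ is invertible. We have $\beta(\fm_y)=y$ at the non-exceptional points, and Lemma \ref{continuous} extends this to the exceptional point. So $\Theta_x=L\theta_x$ in all cases, and \eqref{hom} equals $V_x$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{kisin}]
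Let $R^+$ be the image of $Z_{\cB}$ in $R$, and $\mathcal X$ its rigid generic fibre. It is a smooth curve. The analytification of $\beta$ is injective on $\mathcal X(\Qb)$. In characteristic zero it is therefore \'etale, and it preserves residue fields at classical points. So it is an open immersion on each affinoid of $\mathcal X$, and hence on $\mathcal X$. Since $R$ is normal, it is the ring of bounded functions on $\mathcal X$: apply \cite[Theorem 7.4.1]{dJ} to the normalization of $R^+$.

Suppose that some point of $\PP(L)$ lies outside $U_{\cB}$, and take it as the point at infinity. Then $\beta$ is given by an element of $R$. The minimal polynomial of $x$, evaluated at this element, generates $\fm_x$. So the regular one-dimensional ring $R$ is a finite product of principal ideal domains.

The $U_{\cB}$ are disjoint, so at most one contains $\PP(L)$. It remains to show that infinitely many are nonempty. If $U_{\cB}\ne\emptyset$, then $\bN^+(\hL)$ has infinite rank over $O$, so $\hL^+/\varpi$ has infinite length. By Lemma \ref{fg}(1), this representation has quotients in infinitely many blocks. For these blocks the torsion-free module $\bN^+(\hL)$ is nonzero, and so $U_{\cB}\ne\emptyset$.
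\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Define
\[
\rho=\Hom_{E_{\cB}}(\nn_{\cB},\bN),\qquad
\bPi'=\bN^*\otimes_{E_{\cB}}P_{\cB},
\]
where $(-)^*$ now denotes the $R$-dual. By Propositions \ref{regular} and \ref{gabriel}(3), $\nn_{\cB}=\bN\otimes_R\mathcal V$ for a finitely generated $R$-module $\mathcal V$ with a continuous action of $\sG$. By Propositions \ref{gabriel}(2) and \ref{multiplicity}, the fibre of $\mathcal V$ at $\fm_x$ is the dual of $V_x$. As $R$ is reduced, $\mathcal V$ is projective of rank two. Hence $\rho=\mathcal V^*$, and
\[
\nn_{\cB}^*=\bN^*\otimes_R\rho,\qquad\rho/\fm_x\cong V_x,\qquad\bPi'/\fm_x\cong\Pi_x' .
\]
The last isomorphism holds because $\bN^*/\fm_x$ is the simple module above $\fm_x$. We take $\rho$ and $\bPi'$ as the families in the theorem.

Put $\check R^+=\Hom_O^{\mathrm{cont}}(R^+,O)$, and consider the equivariant map
\[
\Hom_{R^+}(\nn_{\cB}^+,R^+)\otimes_{R^+}\check R^+\longrightarrow\Hom_O^{\mathrm{cont}}(\nn_{\cB}^+,O)=\mm_{\cB}^+ .
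\]
The analogous map for a finite free module is bijective. Since $\nn_{\cB}$ is projective, multiplication by some power of $p$ on $\nn^+_{\cB}$ factors through a finite free $R^+$-module. So this power kills the kernel and the cokernel. Tensor with $P_{\cB}$ over $E_{\cB}$, complete $p$-adically and invert $p$. We obtain
\[
\bPi'\otimes_R\rho\hot_R\check R\cong\Lambda_{\cB}[1/p].
\]
Together with Proposition \ref{gabriel}(1), this gives the formula for $H$. Summing over $\lambda$ and $M$ proves the theorem.
\end{proof}

\begin{remark}\label{unique}
By Morita equivalence, two finitely generated $E_{\cB}\otimes R$-modules with simple fibres differ by an invertible $R$-module. The same holds for two projective families of Galois representations with fibres $V_x$, since the image of $R[\sG]$ in their endomorphisms is the same Azumaya algebra. So when $R$ is a product of principal ideal domains, our two families are those of \cite{CDN2,V2}. By Theorem \ref{kisin}, this holds for all blocks once $L$ is large enough in terms of $(\lambda,M)$. For smaller $L$ there is at most one block where a choice may be involved, and the proof above makes it.

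Modulo each power of $\varpi$, our maps are induced by continuous maps between compact modules of finite length. So the isomorphism also respects the weaker topology obtained from the limits in \S\ref{cohom}.
\end{remark}

\begin{proof}[Proof of Theorem \ref{operators}]
If $\nn$ is a finitely generated projective $R$-module, then $\bigcap_x\fm_x\nn=0$. By the Hahn--Banach theorem,
\begin{equation}\label{dense}
\textstyle\sum_x\nn'[\fm_x]\text{ is dense in the Banach space }\nn'.
\end{equation}

Apply this to $\nn_{\cB}$. The images of the maps $P_{\cB}\to H$ given by elements of $\nn_{\cB}'=\mm_{\cB}^+[1/p]$ span a dense subspace of $\Lambda_{\cB}[1/p]$. An element killed by $\fm_x$ factors through a finite sum of copies of $\Pi_x'$. By Proposition \ref{multiplicity}, applied after extending scalars, the images of all such elements span $H_x$. So $\Lambda_{\cB}[1/p]$ is the closure of $\sum_{x\in U_{\cB}}H_x$. By Proposition \ref{cutout}, the norm defined by $\Lambda$ is equivalent to the operator norm on all of $H$. This proves (3).

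It follows that $H$ is the closure of $\sum_xH_x$. Its elements are limits of operators of finite rank, so they are compact. The converse was noted at the end of \S\ref{equations}. This proves (2).

For (1) we must show that $\sK_0=\sK$. Proposition \ref{multiplicity} gives $\sK_0\subset\sK$. It also shows that $\sK/\sK_0$ is the common kernel of all $G$-maps $\Xi\to\Pi_x$. Suppose that this kernel contains a vector $v\in\Xi^+\smallsetminus\varpi\Xi^+$. The subrepresentation of $\Xi^+/\varpi$ generated by $v$ has an irreducible quotient, which embeds in some $J_{\cB}$. By Lemma \ref{fg}(2), we get a map $\Xi^+/\varpi\to J_{\cB}$ that does not kill $v$. As $\bN^+(\Xi)$ is torsion free, this map lifts to an element of $\bN^+(\Xi)'$. So evaluation at $v$ is a nonzero continuous map $\bN(\Xi)'\to P_{\cB}'[1/p]$.

On the other hand, this map vanishes on each $\bN(\Xi)'[\fm_x]$, whose elements are $G$-maps from $\Xi$ to a finite sum of copies of $\Pi_x$. Since $\bN(\Xi)=\bN\otimes_R\mathcal I$ is projective, this contradicts \eqref{dense}.
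\end{proof}

\end{document}
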